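\documentclass[10pt]{article}
\usepackage[hmargin=32mm,vmargin=36mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\newcommand{\bd}{\partial}
\newcommand{\T}{\mathcal{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cl}{\mathrm{cl}}

\title{Computing the clasp number and ribbon number of a knot \\
using drilling and normal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The clasp number and the ribbon number of a knot count the fewest
self-intersections, of a prescribed kind, in an immersed disc that the knot
bounds. No general algorithm has been available for either invariant.
We give (i)~an algorithm that computes the clasp number of any knot, and
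(ii)~an algorithm that decides whether a knot bounds a ribbon disc with at most
$r$ singularities, and hence computes the ribbon number of any ribbon knot.

Both algorithms rest on a computable bound: if a disc of the required kind exists,
then one can be found inside a small triangulation of the 3-sphere. The same
method decides whether a given tangle occurs in a given knot. The algorithms are
of theoretical interest only.
\end{abstract}

\section{Introduction}

Many knot invariants are defined by minimising over the surfaces that a knot
bounds. If these surfaces are embedded then normal surface theory often supplies
an algorithm, as it does for the genus \cite{hlp} and the crosscap number
\cite{jrst}. If they may cross themselves then far less is known.

Here we study two invariants of the second kind. The \emph{clasp number} $\cl(K)$,
which goes back to Shibuya \cite{shibuya}, is the fewest clasps in an immersed
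disc bounded by $K$. The \emph{ribbon number} $r(K)$, introduced by Mizuma
\cite{mizuma}, is the fewest singularities in a ribbon disc bounded by $K$.

Known values come from matching a construction against a lower bound.
Kadokami and Kawamura \cite{kk} tabulate what is known of clasp numbers up to ten
crossings. The knots of clasp number one are the doubled knots, but those of clasp
number two are only partly classified, even amongst fibred knots of genus two
\cite{ito}. Friedl, Misev and Zupan \cite{fmz} find the ribbon numbers up to eleven
crossings, with three exceptions. They also point out the basic obstacle: for each
$r\geq2$ there are infinitely many knots of ribbon number $r$, so one cannot
simply list them. To our knowledge, no algorithm was known for either invariant.

In this paper we show that, for every knot $K$ and integer $r$, the conditions
$\cl(K)\leq r$ and $r(K)\leq r$ are decidable. There are no restrictions on $K$.
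It follows that ribbon knots can be recognised if and only if their ribbon numbers
are bounded by a computable function of the crossing number.

The closest earlier work is that of Matou\v{s}ek, Sedgwick, Tancer and Wagner
\cite{mstw}, who decide whether a 3-manifold embeds in $S^3$. This does not apply
directly: a neighbourhood of a singular disc always embeds in $S^3$, and the
difficulty is to control the knot type of its boundary. We must therefore embed
into the exterior of $K$, with prescribed behaviour on the boundary torus.
Schmalian \cite{schmalian} solves the related problem of deciding whether one
manifold is a Dehn filling of another, where the missing pieces are solid tori.
In our setting they can have any genus.

In Section~\ref{s-shells} we set up this embedding problem in terms of
\emph{shells}. In Section~\ref{s-surfaces} we show that any shell can be modified,
in a controlled way, until it contains a given essential surface. This combines
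the short meridian strategy of \cite{mstw} with the average length estimate of
Jaco and Rubinstein (see \cite{jrs}). Lackenby \cite{lackenby} plays essential
surfaces against long meridians in a similar way.

One would now like to cut along the surface and use induction. This fails, because
the surface can be matched with its copy in the shell by infinitely many mapping
classes. Our main new step, in Section~\ref{s-drill}, is to apply the result of
Section~\ref{s-surfaces} a second time, in the cut-open manifold. This shows that
certain curves on the surface cross the shell only a bounded number of times, so
they can be drilled out. We repeat until only discs remain, and for discs there is
no ambiguity. The order in which we find these curves is modelled on the treatment
of $I$-bundles in the Haken--Matveev recognition algorithm \cite{matveev}.
Section~\ref{s-alg} gives the algorithms for knots, and Section~\ref{s-disc}
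discusses tangles and the limits of the method.

\section{Preliminaries}

We recall here the material that we need from knot theory and 3-manifold topology.
Fuller accounts can be found in \cite{hatcher,jaco,matveev}. All spaces and maps
are piecewise linear.

Consider an immersed disc in $S^3$ with boundary a knot $K$, whose
self-intersections are disjoint transverse double arcs. Each double arc has two
preimages in the disc. It is a \emph{clasp} if each preimage has exactly one end on
the boundary of the disc. It is a \emph{ribbon singularity} if one preimage has
both ends on the boundary and the other has neither. In a \emph{clasp disc} or a
\emph{ribbon disc}, all double arcs are of the corresponding kind. Every knot
bounds a clasp disc. A \emph{ribbon knot} is one that bounds a ribbon disc.

In this paper a \emph{manifold} is a compact oriented 3-manifold that embeds in
$S^3$ and has no closed components. Such a manifold contains no Klein bottle or
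projective plane, and every closed connected surface in it separates. In
particular, every Seifert fibred submanifold has a planar base. A manifold is
\emph{atoroidal} if every incompressible torus is boundary parallel. We write $M|S$
for $M$ cut open along a surface $S$. The \emph{lids} of an $I$-bundle are the
components of the associated $\bd I$-bundle.

\begin{theorem}[Matou\v{s}ek, Sedgwick, Tancer and Wagner, 2018]\label{t-mstw}
It is decidable whether a triangulated compact 3-manifold embeds in $S^3$.
\end{theorem}

Our arguments involve a size parameter $t$ and some fixed data, such as a
triangulated manifold and a surface in it. A quantity is \emph{bounded} if it is at
most a computable function of these, and a triangulation is bounded if its number
of simplices is. By Theorem~\ref{t-mstw} we can list all manifolds with bounded
triangulations. If a construction is known to be possible for each member of such
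a list, then exhaustive search finds it, and so its result is again bounded.
We use this principle throughout. We also use the standard algorithms that find
essential spheres and discs, test surfaces for incompressibility, and construct
JSJ decompositions \cite{jt,matveev}.

A triangulation $\T'$ \emph{refines} $\T$ if each simplex of $\T$ is a subcomplex
of $\T'$. If two bounded triangulations refine the same triangulated surface, then
after an isotopy that preserves each simplex of that surface they have a bounded
common refinement. This follows from the Alexander trick, and it lets us glue
bounded triangulations together without further comment.

A \emph{pattern} on a manifold $Q$ is a graph $\Gamma\subset\bd Q$, possibly with
circle components, whose complementary \emph{faces} are incompressible. A surface
is \emph{clean} if it misses $\Gamma$. An incompressible surface $G$ is
\emph{$\Gamma$-incompressible} if, whenever a clean disc has boundary made from an
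arc in $\bd Q$ and an arc $\beta$ along which it meets $G$, the arc $\beta$ cuts a
clean disc from $G$.

Triangulate $Q$ with $\Gamma$ in the 1-skeleton. Every normal surface is a sum of
\emph{fundamental} surfaces from a finite computable list. The Euler
characteristic, the number of points on $\Gamma$, and the \emph{weight} (the number
of points on the 1-skeleton) are all additive. In a sum $G=G_1+G_2$, the curves and
arcs of $G_1\cap G_2$ cut the summands into \emph{patches}. The sum is
\emph{reduced} if $|G_1\cap G_2|$ is least amongst all such expressions for $G$
with isotopic summands. The following result comes from \cite{jo}; for the version
with patterns see \cite[Section~4.1]{matveev} and
\cite[Lemma~2.2 and Theorem~2.3]{mijatovic}.

\begin{theorem}[Jaco and Oertel, 1984]\label{t-jo}
Let $Q$ be irreducible, and let $G=G_1+G_2$ be a two-sided $\Gamma$-incompressible
normal surface of least weight under isotopies that preserve $\Gamma$. Then $G_1$
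and $G_2$ are $\Gamma$-incompressible. If the sum is reduced then so are its
patches, and no patch is a clean disc that meets $\bd Q$ in at most one arc.
\end{theorem}

A \emph{pair} $(M,F)$ is an irreducible manifold $M$ with a compact incompressible
subsurface $F\subset\bd M$ that has no disc components. We allow $F=\emptyset$.
The \emph{characteristic submanifold} of a pair is described by the following
result \cite{js,johannson}, and it can be constructed algorithmically
\cite{jt,matveev}.

\begin{theorem}[Jaco and Shalen, Johannson, 1979]\label{t-char}
For each pair $(M,F)$ there is a submanifold $\Sigma\subset M$ with the following
properties. Each component is either an $I$-bundle that meets $\bd M$ in its lids,
or a Seifert manifold that meets $\bd M$ in fibred annuli and tori. We have
$\Sigma\cap\bd M\subset F$. The frontier of $\Sigma$ consists of incompressible
annuli and tori that are not parallel into $F$. Every incompressible annulus with
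boundary in $F$ is either parallel into $F$ or isotopic in $(M,F)$ into $\Sigma$.
\end{theorem}

The \emph{fixed part} of a pair is the closure $\Phi$ of $\bd M\setminus F$. It
always carries a triangulation, whose 1-skeleton we denote by $\Pi$. A two-sided
properly embedded surface $S$, possibly disconnected, is \emph{essential} in
$(M,F)$ if:
\begin{enumerate}[(i)]
\item $S$ is incompressible, and no component is a sphere or a boundary parallel
disc or annulus;
\item whenever a disc has boundary made from an arc in $F$ and an arc $\beta$ along
which it meets $S$, the arc $\beta$ cuts from $S$ a disc that misses $\Phi$;
\item $\bd S$ is transverse to $\Pi$, meets each triangle of $\Phi$ in at most one
arc, and meets each annulus component of $\Phi$ in spanning arcs or core circles.
\end{enumerate}
The condition on triangles can always be arranged by subdividing $\Phi$. It implies
that $S$ is $\Pi$-incompressible. The \emph{complexity} of $S$ is
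\[ c(S)=-\chi(S)+|\bd S\cap\Pi|+|S|, \]
where $|S|$ is the number of components.

A homeomorphism of $M$ is \emph{admissible} if it is a composite of homeomorphisms
that fix $\bd M$ pointwise, Dehn twists along incompressible annuli with boundary
in $F$, and isotopies that preserve each simplex of $\Phi$. A twist along an
annulus acts on $\bd M$ by a left twist at one end and a right twist at the other.
It therefore acts trivially on $F$, up to isotopy, if its two ends are parallel
in~$F$.

\section{Shells}\label{s-shells}

The object that we wish to embed is a neighbourhood of a singular disc together
with the boundary of the knot exterior. Induction forces us to work with a larger
class of objects.

\begin{defn}
A \emph{shell} in a pair $(M,F)$ is a compact 3-dimensional submanifold
$N\subset M$ that contains a neighbourhood of $\bd M$, together with a
triangulation $\T$ of $N$ that refines the triangulation of $\Phi$. We write
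$\bd_1N=\bd N\setminus\bd M$ and $\Psi=F\cup\bd_1N$. The closure of $M\setminus N$
is denoted by $H$, and its components are the \emph{holes}.
\end{defn}

A bounded shell is one whose triangulation $\T$ is bounded. It may still lie inside
$M$ in an arbitrarily complicated way.

\begin{defn}
Let $F=\emptyset$. A \emph{copy} of a shell is an orientation-preserving embedding
$f\colon N\to M$ that preserves each simplex of $\bd M$, such that two components
of $\bd_1N$ border the same hole if and only if their images do. The \emph{cost} of
the shell is the least size of a triangulation of $M$ that refines $f(\T)$, taken
over all copies $f$. We call $M$ \emph{economical} if there is a computable bound
on the cost of every shell with at most $t$ tetrahedra.
\end{defn}

By the Alexander trick we may assume that a copy is the identity on $\bd M$.
Being economical does not depend on the triangulation of $\bd M$, and it can be
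checked one component at a time. Our goal is to prove that every irreducible
manifold is economical.

\begin{lemma}\label{l-ball}
A ball is economical, with a bound that does not depend on the triangulation of
its boundary.
\end{lemma}

\begin{proof}
Cone off $\bd M$, so that the shell lies in $S^3$. By Theorem~\ref{t-mstw} and
exhaustive search, each of its components embeds in a bounded triangulation of
$S^3$ that refines it. After a reflection if necessary, the orientations agree.

The components and the holes are the vertices of a tree, with one edge for each
component of $\bd_1N$. We rebuild this tree, starting from the coned component.
Suppose the next component should face an existing hole along a surface $Y$. Take
the connected sum of the two triangulated 3-spheres, using one tetrahedron in that
hole and one in the complementary region that $Y$ bounds. When the tree is
complete, removing the cone leaves a ball that contains the required copy.
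\end{proof}

We also need to measure graphs against a shell. Let $J\subset M$ be a graph that
meets $\bd M$ only in vertices of degree one, each inside a triangle of $\Phi$.
Its \emph{length} $\ell(J,\T)$ is the least number of points in which $J$ meets the
2-skeleton of $\T$, taken over all general positions that $J$ can reach by
isotopies of $M$ that preserve each simplex of $\Phi$. Travel inside a hole adds
nothing to the length.

We modify shells using four \emph{moves}.
\begin{enumerate}
\item \emph{Enlarge.} Pass to a shell $(N',\T')$ where $N\subseteq N'$ and $\T'$
refines $\T$.
\item \emph{Compress.} Remove from $N$ a subcomplex $U=D\times[-1,1]$, where $D$ is
a properly embedded disc with boundary in $\bd_1N$.
\item \emph{Fill.} Add to $N$ a ball $U\subset M$ whose boundary is a subcomplex in
the interior of $N$, and triangulate $U$ as a cone.
\item \emph{Twist.} Replace $\T$ with $h(\T)$ for a homeomorphism $h$ of $N$.
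Either $h$ is the end of an isotopy that preserves each simplex of $\Phi$, or $h$
is supported in a subcomplex $U$ of the following kind: $U$ is an $I$-bundle over a
connected surface with non-empty boundary, $U$ meets $\bd N$ in its lids, these
lids lie in $\Psi$, and at least one lies in $\bd_1N$.
\end{enumerate}

\begin{lemma}\label{l-moves}
Suppose a move takes a bounded shell $(N,\T)$ to a bounded shell $(N',\T')$.
\begin{enumerate}[(i)]
\item There is a bounded $C$ for which $\ell(J,\T)\leq C\,\ell(J,\T')$ for every
graph $J$.
\item If $F=\emptyset$ and $(N',\T')$ has bounded cost, then so does $(N,\T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are immediate for enlargements and isotopies. In the other cases, $\T$
and $\T'$ agree outside $U$.

For (i) it is therefore enough to move $J$ off $U$ while multiplying its number of
crossings with $\T'$ by a bounded factor. Let $\Delta$ be the dual graph of $\T'$,
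with an edge leaving $N'$ through each boundary triangle that is not in $F$. Given
$J$ with $k$ crossings, we can isotope it so that $J\cap N'$ lies in a thin
neighbourhood of $\Delta$ and runs at most $k$ times along each edge. Any knotting
is confined to small balls around the vertices.

Attach an outer collar to $\bd_1N'$, and extend $\Delta$ across it. For a filling
or a twist, an isotopy of this larger manifold that fixes its boundary shrinks $U$
into a small neighbourhood of a point, a graph, or a lid in $F$. Hence $\Delta$ can
be isotoped off $U$. The new position of $\Delta$ depends only on $(\T',U)$, so it
has boundedly many crossings, and $J$ follows it. For a compression we move
$\Delta$ off the two discs $D\times\{\pm1\}$ in the same way. We then push $J$
radially out of $U$, away from a core arc that it misses.

For (ii), let $f$ be a copy of $N'$ that realises its cost. After a twist, $f\circ
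h$ is a copy of $N$ of the same cost. After a filling, $N\cap U$ is a shell in the
ball $U$, and we insert the copy given by Lemma~\ref{l-ball} into $f(U)$. After a
compression, the discs $f(D\times\{\pm1\})$ border the same hole. We reattach the
1-handle along a simplicial arc in a bounded subdivision of that hole.
\end{proof}

\begin{defn}
Let $F=\emptyset$. A graph $J\subset M$ is \emph{short} if, for every bounded shell,
there is a homeomorphism $g$ of $M$ that preserves each simplex of $\bd M$ and for
which $\ell(g(J),\T)$ is bounded.
\end{defn}

\emph{Drilling} $J$ means removing the interior of a regular neighbourhood of $J$.

\begin{lemma}\label{l-drill}
If $J$ is short and drilling $J$ gives an economical manifold, then $M$ is
economical.
\end{lemma}

\begin{proof}
Take a bounded shell. After applying a homeomorphism to it, we may assume that $J$
crosses the 2-skeleton of $\T$ a bounded number of times. Let $N_0$ be a thin
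neighbourhood of this 2-skeleton in $N$. Let $V\subset V'$ be thin regular
neighbourhoods of $J$, so that $V'\cap N_0$ is a bounded collection of standard
cylinders $D^2\times I$. Then $N_0\cup V'$ has a bounded triangulation that refines
both the 2-skeleton of $\T$ and a fixed triangulation of $V$.

Removing $V$ leaves a bounded shell in the drilled manifold, and by hypothesis this
has a copy of bounded cost. Extend the copy over $V$ by the identity, and restrict
it to $N_0$. Each hollow tetrahedron of $N_0$ now surrounds a hole bounded by a
single sphere. This hole is a ball, so the copy extends to $N$.
\end{proof}

\section{Placing a surface inside a shell}\label{s-surfaces}

In this section we show that the moves allow a shell to absorb any essential
surface. We begin with two linear estimates, and finish with the main result,
Theorem~\ref{t-absorb}.

Call $(Q,\Gamma)$ \emph{simple} if it satisfies the following conditions. The
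manifold $Q$ is irreducible, each edge of $\Gamma$ borders two different faces, and
there is no clean M\"obius band. Moreover, every clean $\Gamma$-incompressible
annulus or torus is parallel to a clean torus in $\bd Q$, or to an annulus in
$\bd Q$ that meets $\Gamma$ only in core circles. Our first lemma is a linear form
of the finiteness argument in \cite[Section~6.3]{matveev}.

\begin{lemma}\label{l-simple}
Let $(Q,\Gamma)$ be simple, with a bounded triangulation. Let $G$ be a two-sided
$\Gamma$-incompressible surface such that no component is a sphere, torus, clean
disc or clean annulus, and $\bd G$ forms no bigon with a circle of $\Gamma$. Then
an isotopy that preserves $\Gamma$ takes $G$ to a normal surface of weight at most
a bounded multiple of $-\chi(G)+|\bd G\cap\Gamma|$.
\end{lemma}

\begin{proof}
Make $G$ normal and of least weight. By additivity, it suffices to show that each
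fundamental summand $Z$ has $-\chi(Z)+|\bd Z\cap\Gamma|\geq1$. A closed curve
cannot cross $\Gamma$ exactly once, so otherwise $Z$ is a sphere, torus, clean disc
or clean annulus. Write $G=G'+Z$ in reduced form. Since $Z$ is not a component of
$G$, it meets $G'$. By Theorem~\ref{t-jo}, $Z$ is then a $\Gamma$-incompressible
annulus or torus, and $G'\cap Z$ consists of essential circles or spanning arcs
in~$Z$.

Let $W$ be the product region between $Z$ and $\bd Q$. Each patch of $G'$ in $W$ is
an annulus or rectangle that is either vertical or parallel into $Z$. Suppose some
patch is parallel into $Z$, and take an innermost product region between it and a
patch of $Z$. The sum switches the surfaces along the two edges of this region. If
both switches join the two patches then $G$ has a torus or clean annulus component.
If neither does then swapping the patches shows that the sum was not reduced. If
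exactly one does then an isotopy of $G$ across the region lowers its weight.

Hence all patches in $W$ are vertical. Two adjacent switches in opposite directions
would give $G$ a clean annulus or disc component inside $W$, or a disc that forms a
bigon with $\Gamma$. A clean annulus component also arises if $Z$ is an annulus and
$G'\cap Z$ consists of circles. In the only remaining case, $G$ is obtained from
$G'$ by spinning its boundary around $W$. This isotopy preserves $\Gamma$, and $G'$
has smaller weight than $G$, which is a contradiction.
\end{proof}

\begin{lemma}\label{l-length}
Let $(N,\T)$ be a bounded shell in $(M,F)$, where $N$ is irreducible and $\bd_1N$
is incompressible in $N$. Let $P$ be essential in $(N,\Psi)$. Then there is an
admissible homeomorphism $g$ of $M$ that is the identity on $H$, and a bounded
sequence of refinements and twists that takes $\T$ to a bounded triangulation
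$\T'$, such that:
\begin{enumerate}[(i)]
\item the curves $\bd g(P)\cap\bd_1N$ cross the edges of $\T'$ at most
$C\cdot c(P)$ times, where $C$ is bounded independently of $P$;
\item $g(P)$ is a subcomplex of a refinement of $\T'$ whose size is bounded in
terms of $\T$ and $c(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $O(c)$ for a bounded multiple of $c(P)$.

\smallskip\noindent\emph{Step 1: Decomposing $N$.}
The double $DN$ of $N$ along $\Psi$ is irreducible. Take its JSJ tori, together
with one torus parallel to each incompressible torus in $\bd DN$. This system can
be made invariant under the reflection, as can the Seifert fibrations of its pieces
\cite{bonahon,meeks-scott}. Discard any tori that are components of $\Psi$. The
rest meet $N$ in a system $\J$ of tori and of annuli with boundary in $\Psi$.

Thicken each component of $\J$ to a product \emph{layer}. For those that come from
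$\bd DN$, extend the layer to the corresponding annulus or torus of $\Phi$. Call
the remaining pieces of $N$ \emph{blocks}. Give each block $Q$ the pattern formed
by $\Pi\cap Q$ and the boundaries of the annuli in which $Q$ meets the layers.
A block is then one of three kinds:
\begin{itemize}
\item a simple block, arising from an atoroidal piece of $DN$ that is not Seifert
fibred;
\item an $I$-bundle whose lids are $Q\cap\Psi$;
\item a Seifert manifold that meets $\Psi$ and the layers in unions of fibres.
\end{itemize}
We count $T^2\times I$ with both ends in $\Psi$ as an $I$-bundle, and a solid torus
that misses $\Psi$ as simple. Ball components bounded by $\Psi$ miss $P$ and can be
ignored. Refine $\T$ so that the blocks, the layers and the finitely many annuli
specified below are subcomplexes.

\smallskip\noindent\emph{Step 2: Counting intersections.}
Isotope $P$ to meet $\J$ minimally, first on the boundary and then in the interior.
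Components parallel to $\J$ become parallel copies inside the layers, and need no
further attention. The usual innermost curve and outermost arc arguments show that
$P$ meets each layer in a product. They also show that $P\cap Q$ is incompressible
with respect to the pattern of each block $Q$, forms no bigons with its circles,
and has no component that can be pushed across $\J$.

It follows that the double $DP$ meets the JSJ tori in essential circles, and that
every annulus of $DP$ between two such circles is essential in its piece. Such an
annulus forces the piece to be Seifert fibred, with the annulus vertical. Two
consecutive annuli would therefore give matching fibrations on the two sides of a
JSJ torus, which is impossible. So these circles occur in parallel families of size
at most two, and there are $O(c)$ of them. In the layers that reach $\Phi$, the
surface $P$ is governed by $\bd P\cap\Phi$, which has bounded length. Hence
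$|P\cap\J|=O(c)$, and the complexities of the surfaces $P\cap Q$ sum to $O(c)$.

\smallskip\noindent\emph{Step 3: Simplifying each block.}
We arrange that each $P\cap Q$ has boundary of length $O(c)$, and has size bounded
in terms of $c(P)$. In a simple block, Step~2 leaves no torus or clean annulus
components, and so Lemma~\ref{l-simple} applies. In the other blocks we can make
$P\cap Q$ vertical or horizontal \cite[Proposition~5.6]{johannson}.

A vertical surface lies over $O(c)$ disjoint arcs and curves in the base. These
fall into boundedly many parallel families, which can be arranged in finitely many
ways up to Dehn twists of the base. (The twists generate a subgroup of finite index
in the mapping class group, even if the base is non-orientable.) A product of
twists therefore gives them total length $O(c)$. In a Seifert block this product
lifts to a homeomorphism supported in the interior. In an $I$-bundle it lifts to a
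product of twists along vertical annuli, and if the base is closed we may take
these to miss the fibres over some disc. A horizontal surface in an $I$-bundle
consists of $O(c)$ parallel copies of a lid, and needs no twisting.

This leaves a horizontal surface of degree $d$ in a Seifert block $Q$. If $Q$ meets
an annular layer or a layer that reaches $\Phi$, then $d=O(c)$ by Step~2. Otherwise
the base orbifold has negative Euler characteristic, which again gives $d=O(c)$.
Remove neighbourhoods of the exceptional fibres to obtain $B\times S^1$, where $B$
is planar with boundary circles $b_1,\dots,b_m$. Up to isotopy along the fibres,
$P\cap Q$ is determined by $d$ and by its algebraic intersection numbers $e_j$ with
the $b_j$. These satisfy $\sum e_j=0$.

Suppose the torus over $b_j$ misses $\Psi$. Then it bounds a fibred solid torus, or
lies across a layer from $\Phi$, from a simple block, or from a Seifert block with
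a different fibre slope. In the last case $P$ has intersection number $O(c)$ with
both fibre slopes. In every case we obtain $e_j=O(c)$. Now suppose the tori over
$b_j$ and $b_k$ both meet $\Psi$. A twist along a vertical annulus that joins them,
with its ends in $\Psi$, adds $(d,-d)$ to $(e_j,e_k)$. Using fewer than $m$ such
annuli, we make all but one of these numbers at most $d$ in absolute value. The
last is then $O(c)$, since $\sum e_j=0$.

\smallskip\noindent\emph{Step 4: Matching across the layers.}
In each layer, $P$ is now a product whose two ends have length $O(c)$. Once the
ends are fixed, there are boundedly many such products (in terms of $c(P)$) up to
isotopy and twisting along the central annulus or torus. This gives~(ii).

For (i), the only case to check is an annular layer in which $P$ consists of $k>0$
rectangles. Each rectangle has two sides in $\Psi$ and two sides at the ends of the
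layer. The latter wind $O(c)/k$ times around the layer, and the winding numbers of
all four sides sum to zero. A twist along the central annulus transfers one unit of
winding between the two sides in $\Psi$. We use this to untwist one of them, which
leaves the other with winding number $O(c)/k$. After straightening, these sides
have total length $O(c)$.

\smallskip\noindent\emph{Step 5: Sorting the twists.}
Apart from isotopies, we have applied three kinds of homeomorphism to $P$: those
supported in the interior of $N$, twists along annuli with both ends in $F$, and a
bounded number of factors that are each supported in an $I$-bundle as in Move~4.
The first two kinds extend to admissible homeomorphisms of $M$, and so do their
conjugates by the others. We can therefore write the composite as $u\circ g$, where
$g$ is admissible and $u$ collects the isotopies and the factors of the third kind.
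Set $\T'=u^{-1}(\T)$. This is reached from $\T$ by a bounded number of twist moves.
\end{proof}

\begin{theorem}\label{t-absorb}
Let $S$ be essential in $(M,F)$. From any bounded shell, a bounded sequence of
moves through bounded shells leads to a shell in which $g(S)$ is a subcomplex, for
some admissible homeomorphism $g$.
\end{theorem}

\begin{proof}
Let $\sigma$ be the sum of $2\cdot\mathrm{genus}-1$ over the components of $\bd_1N$
that are not spheres. If $N$ is reducible, we fill the ball in $M$ bounded by a
reducing sphere. This lowers $|\bd_1N|$ and does not raise $\sigma$. If $\bd_1N$ is
compressible in $N$, we compress it. This lowers $\sigma$ and raises $|\bd_1N|$ by
at most one. In the remaining case we will either finish, or attach a 2-handle
along an essential curve in $\bd_1N$, which changes $\sigma$ and $|\bd_1N|$ just as
a compression does. The number of rounds is therefore bounded.

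So assume that $N$ is irreducible and $\bd_1N$ is incompressible in $N$. For $S$
transverse to $\bd_1N$, write $P=S\cap N$. Let $\chi^*$ be $-\chi(P)$ plus the
number of disc components of $P$ with boundary in $\bd_1N$. Replace $S$ with an
admissible image that minimises $(\chi^*,|S\cap\bd_1N|)$ lexicographically. We
claim that $P$ is essential in $(N,\Psi)$.
\begin{itemize}
\item A disc component with boundary in $\bd_1N$ is boundary parallel. Pushing it
into $H$ removes curves and does not raise $\chi^*$.
\item Suppose $D$ is a compressing disc for $P$, or a disc that violates
condition~(ii) along $F$. Since $S$ is essential, $D\cap S$ cuts from $S$ a disc
$E$ that misses $\Phi$ and is not contained in $P$. By irreducibility, an isotopy
of $S$ replaces $E$ with $D$. This too removes curves and does not raise $\chi^*$.
\item Suppose $D$ violates condition~(ii) along $\bd_1N$. An isotopy of $S$ across
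$D$ lowers $\chi^*$, unless it turns an annulus with both ends in $\bd_1N$ into a
disc. In that case it preserves $\chi^*$ and lowers the number of curves.
\end{itemize}
The remaining conditions are inherited from $S$, which proves the claim. In
particular, every curve of $S\cap\bd_1N$ is essential in $\bd_1N$.

Let $p$ be the number of disc components of $S\cap H$. Then
$-\chi(P)\leq-\chi(S)+p$.

\smallskip\noindent\emph{Case $p>0$.}
At most $p$ components of $P$ are adjacent to these discs, and their complexities
sum to a bounded multiple of $p$. Some component $P_0$ is therefore adjacent to
$p_0>0$ of the discs, with $c(P_0)/p_0$ bounded. Apply Lemma~\ref{l-length}(i) to
$P_0$. After the moves that it provides, one of these $p_0$ discs has boundary of
bounded length. We enlarge $N$ by a neighbourhood of this disc, which is the
required 2-handle.

\smallskip\noindent\emph{Case $p=0$.}
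Every curve of $S\cap\bd_1N$ is now non-trivial in $S$, and hence in $\pi_1(M)$.
We show that the number of these curves is bounded. Once this is done, $c(P)$ is
bounded and Lemma~\ref{l-length}(ii) makes $P$ a subcomplex of a bounded shell. The
surface $S\cap H$ has bounded topology, so adding a neighbourhood of it completes
the proof.

The curves fall into boundedly many parallel families in $S$, and likewise in
$\bd_1N$. Take the union of the curves and of all the annuli between consecutive
parallel curves in either surface. Its regular neighbourhood has the form
$B\times S^1$, where $B$ is a planar surface with boundedly many components. Each
of $S$ and $\bd_1N$ meets it over a bounded system of disjoint arcs and circles
in $B$.

Fix a component $B_0$ of $B$. Each boundary circle of $B_0$ corresponds to one
complementary region of $B_0\times S^1$ in $M$. The fibre is non-trivial in the
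irreducible manifold $M$. So each region either meets $B_0\times S^1$ in a torus
that is incompressible in the region, or is a solid torus to which the fibration
extends. Call a region \emph{plain} if it is a solid torus with no exceptional
fibre. If $m$ regions are not plain, then nested curves in $B_0$ that enclose
$2,3,\dots,m-2$ of them give $m-3$ disjoint incompressible tori, no two of which
are parallel. Kneser--Haken finiteness in $M$ bounds $m$. In addition, only
boundedly many regions meet $S\cup\bd_1N$.

Add to $B_0\times S^1$ all the plain regions that miss $S\cup\bd_1N$. The result is
$B_1\times S^1$, where $B_1$ is planar with boundedly many boundary circles. Up to
homeomorphisms that fix $\bd B_1$, there are finitely many bounded systems of
disjoint arcs and circles with given endpoints. Some such homeomorphism therefore
moves the system for $S$ so that it meets the system for $\bd_1N$ a bounded number
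of times. Its product with the identity of $S^1$ extends to an admissible
homeomorphism of $M$. Doing this for each $B_0$ changes $P$ only by annuli, and so
preserves $\chi^*$. By minimality, $|S\cap\bd_1N|$ was already bounded.
\end{proof}

\section{Drilling and cutting}\label{s-drill}

We now prove that every irreducible manifold is economical, by cutting it into
balls. Discs are the easy case.

\begin{lemma}\label{l-disc}
Let $D$ be a properly embedded disc in an irreducible manifold $M$. If $M|D$ is
economical then so is $M$.
\end{lemma}

\begin{proof}
If $D$ is boundary parallel then $M$ is homeomorphic to part of $M|D$. Otherwise,
by Theorem~\ref{t-absorb} and Lemma~\ref{l-moves}(ii), it suffices to consider a
bounded shell in which $D$ is a subcomplex. By the Alexander trick we may assume
that the shell refines a fixed triangulation of $D$. Cutting gives a bounded shell
in $M|D$. This has a copy of bounded cost that is the identity on the boundary, and
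we glue this copy back together.
\end{proof}

For any other surface the Alexander trick is unavailable, and we drill instead.
Let $R$ be essential in $(M,\emptyset)$, with no disc components. Write $M_1=M|R$,
and let $F\subset\bd M_1$ consist of the two copies of $R$. We call the components
of $M_1$ \emph{chambers}, and the components of $F$ \emph{sides}. A curve or arc in
$F$ is \emph{rigid} if every twist along an incompressible annulus in $M_1$ with
boundary in $F$ preserves it, up to isotopy of $F$ relative to $\bd F$.

\begin{lemma}\label{l-short}
Let $S$ be essential in $(M_1,F)$. Let $\delta$ be either a component of
$\bd S\cap F$, or a boundary curve of a regular neighbourhood in $F$ of $\bd F$
together with an arc of $\bd S\cap F$. If $\delta$ is rigid, then a parallel copy
$J$ of $\delta$ in its chamber is short in $M$.
\end{lemma}

\begin{proof}
Take a bounded shell in $(M,\emptyset)$, and apply Theorem~\ref{t-absorb} to $R$.
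After applying a homeomorphism of $M$ that preserves each boundary simplex, we
reach a bounded shell $\T'$ in which $R$ is a subcomplex. By
Lemma~\ref{l-moves}(i), it suffices to bound $\ell(J,\T')$.

Cutting along $R$ gives a bounded shell $\T_1$ in $(M_1,F)$. Here we need no
control over how $\T_1$ meets $F$. Apply Theorem~\ref{t-absorb} again, this time to
$S$. We reach a bounded shell $\T_2$ in which $g(S)$ is a subcomplex, for some
admissible homeomorphism $g$ of $M_1$. Then $g(\delta)$ is isotopic to a subcomplex
of a bounded refinement of $\T_2$, and so its parallel copy has bounded length.

Since $\delta$ is rigid, this parallel copy is isotopic to $J$. Hence
$\ell(J,\T_2)$ is bounded, and by Lemma~\ref{l-moves}(i) so is $\ell(J,\T_1)$. The
isotopies involved keep $J$ away from $F$, so they can be performed in $M$. This
bounds $\ell(J,\T')$.
\end{proof}

The next lemma supplies the surfaces $S$.

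\begin{lemma}\label{l-cross}
Let $(Q,F)$ be a pair, where $Q$ is connected and is atoroidal or Seifert fibred.
Let $\gamma\subset F$ be a non-trivial simple closed curve. After subdividing the
fixed part, there is an essential surface $S$ in $(Q,F)$ such that $\gamma$ cannot
be homotoped off $S$ in $Q$.
\end{lemma}

\begin{proof}
It is enough to find any two-sided surface that $\gamma$ cannot be homotoped off.
This property survives compression, boundary compression, isotopy, and the removal
of spheres and of boundary parallel discs and annuli. These operations eventually
make the surface essential.

If $\gamma$ has infinite order in $H_1(Q)$, take a surface dual to a cohomology
class that is non-zero on $\gamma$. Otherwise, suppose $Q$ is Seifert fibred. Then
$Q$ is not a solid torus or $T^2\times I$, and $\gamma$ is not a fibre because the
base is planar. We take an incompressible vertical annulus that is not boundary
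parallel and has both ends on the torus containing $\gamma$.

In the remaining case, Thurston's hyperbolisation theorem \cite{kapovich} gives the
interior of $Q$ a geometrically finite structure whose cusps are exactly the
boundary tori. We claim that the trace of $\gamma$ takes infinitely many values on
representations $\pi_1(Q)\to SL_2(\mathbb{C})$.

If $\gamma$ is parabolic, perform long Dehn fillings on its cusp
\cite{bonahon-otal,comar}. These make $\gamma$ loxodromic, with trace tending to
$\pm2$. If $\gamma$ is loxodromic then it lies in the conformal boundary.
Quasiconformal deformations allow us to surround it by an annulus of arbitrarily
large modulus. This annulus embeds in the quotient torus of the cyclic group
$\langle\gamma\rangle$, and so the translation length of $\gamma$ tends to zero.
This proves the claim.

The trace of $\gamma$ is therefore non-constant on some curve in the character
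variety, and has a pole at an ideal point of that curve. By Culler and Shalen
\cite{cs}, this gives an action of $\pi_1(Q)$ on a tree in which $\gamma$ fixes no
vertex. It also gives a surface such that the fundamental group of each
complementary region does fix a vertex. This is the surface that we need.
\end{proof}

Call a connected surface $R_0\subset M_0$ a \emph{fibre} if $M_0|R_0$ is an
$I$-bundle whose lids are the copies of $R_0$. This includes the case where $R_0$
separates $M_0$ into two twisted $I$-bundles. Fibres are the one obstruction to
finding rigid curves.

\begin{lemma}\label{l-fibre}
Let $M_0$ be connected, irreducible and atoroidal, and let $R_0\subset M_0$ be a
connected incompressible surface with non-empty boundary. Let $L$ be a non-empty
union of disjoint $\pi_1$-injective subsurfaces in the interior of $R_0$, each with
negative Euler characteristic. Suppose the copies of the components of $L$ are
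precisely the lids of a family of disjoint $I$-bundles in $M_0|R_0$. Then $R_0$ is
a fibre.
\end{lemma}

\begin{proof}
Let $F_0$ consist of the two copies of $R_0$. Suppose a vertical arc of one of the
$I$-bundles were homotopic into $F_0$ relative to its ends. For a product bundle,
the groups of two disjoint lids would then be conjugate in $\pi_1(F_0)$. For a
twisted bundle, the group of the lid would have index two in a subgroup of
$\pi_1(F_0)$. Neither is possible for subsurfaces of negative Euler characteristic.

Glue the $I$-bundles along $L$, and let $Z$ be a component of the result. Each
component of $\bd Z$ is a torus made from vertical annuli. By the previous
paragraph and the normal form theorem for graphs of groups, this torus is
incompressible in $M_0$. It is therefore boundary parallel. Since $\pi_1(Z)$ has
non-abelian image in $\pi_1(M_0)$, the parallel region lies outside $Z$. Hence
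$M_0$ is the union of $Z$ and collars $T^2\times I$.

The surface $R_0$ meets these collars in annuli. None has both ends on $\bd Z$,
since an innermost such annulus would make a vertical arc homotopic into $F_0$. So
they all cross the collars, and $R_0$ is a fibre.
\end{proof}

\begin{theorem}\label{t-cut}
Let $M_0$ be connected, irreducible and boundary irreducible. Suppose that one of
the following holds:
\begin{enumerate}[(a)]
\item $M_0$ is Seifert fibred, and $R_0$ is a system of vertical annuli that cuts it
into solid tori;
\item $M_0$ is atoroidal, and $R_0$ is a connected, two-sided, incompressible and
boundary incompressible surface with non-empty boundary that is neither a disc nor
a fibre;
\item $R_0$ is the system of JSJ tori of $M_0$.
\end{enumerate}
If $M_0|R_0$ is economical then so is $M_0$.
\end{theorem}

\begin{proof}
In each case the chambers are atoroidal or Seifert fibred, so Lemma~\ref{l-cross}
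applies to them. We construct a sequence of \emph{stages} $(M,R)$ that starts with
$(M_0,R_0)$ and ends with $R=\emptyset$. At each stage $R$ is an incompressible
subsurface of $R_0$, and $M|R$ is identified with $M_0|R_0$. In particular, $M$ is
irreducible. Each $M$ will be economical if the next one is, which proves the
theorem.

Whenever $R$ has a boundary parallel annulus component, we cut along it. This only
splits a solid torus off $M$. We may therefore assume that $R$ is essential in
$(M,\emptyset)$. Call a component of $R$ or $F$ \emph{large} if it is not an annulus
or a pair of pants.

\smallskip\noindent\emph{Step 1: Removing large components.}
We find a short curve $\delta$ that is non-trivial and non-peripheral in a large
component, and drill it using Lemma~\ref{l-drill}. This cuts $R$ along $\delta$ and
leaves the chambers unchanged. After finitely many repetitions no large component
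remains. By Lemma~\ref{l-short}, we need a rigid $\delta$ and a suitable surface $S$.

In case~(c), a large side $T$ is a torus. If its chamber is Seifert fibred, let $S$
be an essential vertical annulus with both ends on $T$, and let $\delta$ be one of
these ends. Every incompressible annulus in the chamber is vertical or boundary
parallel, so $\delta$ is rigid. If the chamber is not Seifert fibred, then every
incompressible annulus in it with boundary in $F$ is boundary parallel. Every curve
in $T$ is then rigid, and Lemma~\ref{l-cross} gives a surface $S$ with a boundary
curve $\delta$ on $T$.

In case~(b), let $\Sigma$ be the characteristic submanifold of $(M_1,F)$. There are
three possibilities.
\begin{itemize}
\item Some curve $\delta$ of $\bd(\Sigma\cap F)$ is non-peripheral in $F$. Let $S$
be the frontier annulus of $\Sigma$ that ends at $\delta$. By
Theorem~\ref{t-char}, $\delta$ is rigid.
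\item Some large side $Y$ meets $\Sigma$ only in peripheral annuli. By
Theorem~\ref{t-char}, every closed curve in $Y$ is rigid. Apply
Lemma~\ref{l-cross} to a non-peripheral curve in $Y$. Then $\bd S\cap Y$ contains a
non-peripheral closed curve, which we take as $\delta$, or an essential arc
$\alpha$. In the latter case, since $Y$ is large, a regular neighbourhood of
$\alpha\cup\bd Y$ has a boundary curve $\delta$ that is non-trivial and
non-peripheral.
\item Otherwise every large side is, up to a collar, a lid of an $I$-bundle in
$\Sigma$. Lemma~\ref{l-fibre} then shows that $R_0$ is a fibre, contrary to
hypothesis.
\end{itemize}

\noindent\emph{Step 2: Removing pairs of pants.}
A pair of pants has a unique isotopy class of spine shaped like the letter
$\theta$. This spine is short. Indeed, Theorem~\ref{t-absorb} makes $R$ a
subcomplex of a bounded shell, in which we can find such a spine of bounded length,
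and Lemma~\ref{l-moves}(i) transfers the bound to the original shell. Drilling the
spine replaces the pair of pants with three annuli, and leaves the chambers
unchanged.

\smallskip\noindent\emph{Step 3: Removing annuli.}
Now $R$ consists of annuli. We find a short spanning arc in one annulus $A$.
Drilling this arc turns $A$ into a disc, and cutting along that disc gives $M|A$.
By Lemmas~\ref{l-drill} and~\ref{l-disc}, we may then pass to the stage
$(M|A,\,R\setminus A)$.

Call two sides equivalent if their cores are freely homotopic in $M_1$, ignoring
orientation. Suppose some side $Y$ is equivalent to no other. Any incompressible
annulus with boundary in $F$ and one end in $Y$ has both ends in $Y$, so every
spanning arc of $Y$ is rigid. Apply Lemma~\ref{l-cross} to the core of $Y$. Then
$\bd S\cap Y$ contains a spanning arc, and this is short by Lemma~\ref{l-short}.

Otherwise, form a graph with a vertex for each equivalence class and an edge for
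each annulus of $R$. Every vertex has degree at least two, so there is an embedded
cycle. At each vertex of this cycle, the annulus theorem
\cite[Chapter~VIII]{jaco} gives an embedded annulus in $M_1$ that joins the cores
of the two sides used. Annuli at different vertices have non-homotopic cores. They
can therefore meet only in trivial circles, which we remove by isotopy. Their union
is an embedded torus $T\subset M$, and $T$ meets some annulus $A$ of $R$ in exactly
its core.

Twists along $T$ fix $\bd M$, and act transitively on the isotopy classes of
spanning arcs of $A$ with given endpoints. Once Theorem~\ref{t-absorb} has made $R$
a subcomplex, one of these arcs has bounded length. Hence a spanning arc of $A$ is
short.
\end{proof}

\begin{theorem}\label{t-main}
Every irreducible manifold $M$ is economical. Moreover, there is an algorithm that
takes a triangulation of $M$ and an integer $t$, and outputs a bound on the cost of
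every shell with at most $t$ tetrahedra.
\end{theorem}

\begin{proof}
Balls are economical by Lemma~\ref{l-ball}, solid tori by Lemma~\ref{l-disc}, and
other Seifert manifolds by Theorem~\ref{t-cut}(a).

Next let $M$ be connected and atoroidal, but not Seifert fibred or a ball. If
$\bd M$ is compressible, we cut along an essential disc. Otherwise we find a
surface $R_0$ as in Theorem~\ref{t-cut}(b) that is not boundary parallel.
\begin{itemize}
\item If $\bd M$ has a component that is not a torus, then $M$ has no fibres. Take
any non-separating incompressible and boundary incompressible surface.
\item If $\bd M$ consists of two or more tori, then $M$ is hyperbolic and
$b_1(M)\geq2$. The classes of bundle fibres fill open cones over top-dimensional
faces of the Thurston norm ball \cite{thurston}, so some non-zero class is not of
this kind. Take a non-separating component of a norm-minimising surface in that
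class.
\item If $\bd M$ is a single torus, then $M$ is a knot exterior. Every fibre is
then non-separating with longitudinal boundary, because $H_1(M)=\mathbb{Z}$. Apply
Lemma~\ref{l-cross} to the longitude with $F=\bd M$, and take a component with
non-empty boundary. (Surfaces of this kind were first found in \cite{cs2}.)
\end{itemize}
Cutting along any of these surfaces gives irreducible atoroidal manifolds. By
Haken's finiteness theorem for hierarchies
(\cite[Chapter~IV]{jaco}, \cite[Section~4.2]{matveev}), the process terminates.
Lemma~\ref{l-disc} and Theorem~\ref{t-cut}(b) then show that $M$ is economical.

For general $M$, we cut along discs until the boundary is incompressible and then
apply Theorem~\ref{t-cut}(c).

Finally, the sequence of drillings and cuts depends only on $M$, and it can be
found algorithmically. The JSJ tori and characteristic submanifolds are computable,
and the latter tell us which case applies in Steps~1 and~3 above. Each other choice
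is of a surface or curve that we have shown to exist. The properties required of it
(being essential, not being a fibre, or having boundary of a specified kind) are
decidable, so exhaustive search finds it. Each step converts a computable bound for
one manifold into a computable bound for its predecessor, and we compose these.
\end{proof}

\section{An algorithm for clasp and ribbon discs}\label{s-alg}

We return now to knots. The following result is the bound promised in the abstract.

\begin{theorem}\label{t-bound}
From a diagram of a knot $K$ and an integer $r\geq0$, one can compute an integer
$b$ with the following property. If $K$ bounds a clasp disc with at most $r$
singularities, then some triangulation of $S^3$ with at most $b$ tetrahedra
contains, as a subcomplex, such a disc whose boundary is equivalent to $K$. The
same holds for ribbon discs.
\end{theorem}

\begin{proof}
Triangulate the exterior $M$ of $K$, with a meridian and a longitude marked on its
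boundary. This manifold is irreducible. Let $D$ be a clasp or ribbon disc with
$s\leq r$ singularities. The knot passes through the interior of $D$ at $2s$
points. We may therefore assume that $D\cap\bd M$ consists of $2s$ meridians and
one curve parallel to $K$, where this curve crosses each of the meridians once. Its
linking number with $K$ is the signed count of the $2s$ points, and so lies between
$-2r$ and $2r$. After an isotopy, $D\cap\bd M$ is one of boundedly many standard
graphs.

The 2-complex $D\cap M$ has boundedly many combinatorial types. A regular
neighbourhood of $\bd M\cup(D\cap M)$ is therefore a bounded shell with $D\cap M$
as a subcomplex. By Theorem~\ref{t-main}, it has a copy of bounded cost that is the
identity on $\bd M$. Extend this copy by the identity over the solid torus around
$K$. The image of $D$ is a disc of the same kind, with $s$ singularities and with
boundary $K$. The part inside the solid torus is standard, so the triangulation of
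$M$ extends to a bounded triangulation of $S^3$ that contains this disc.
\end{proof}

\begin{algorithm}\label{a-disc}
The input is a diagram of a knot $K$, an integer $r\geq0$, and a choice of
``clasp'' or ``ribbon''. The following steps decide whether $K$ bounds a disc of
that kind with at most $r$ singularities.
\begin{enumerate}
\item Compute the integer $b$ of Theorem~\ref{t-bound}.
\item List all triangulations of $S^3$ with at most $b$ tetrahedra, using 3-sphere
recognition \cite{rubinstein,thompson}.
\item In each triangulation, list all subcomplexes that are discs of the chosen
kind with at most $r$ singularities.
\item Test whether the boundary of any of these discs is equivalent to $K$ or to
its mirror image \cite{matveev}. If so then output \emph{yes}, and otherwise output
\emph{no}.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{t-correct}
Algorithm~\ref{a-disc} terminates and gives the correct answer.
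\end{theorem}

\begin{proof}
Step~3 is a finite search. Each candidate is the image of a simplicial map from a
triangulated disc that uses each triangle at most once, and the conditions on its
double arcs are combinatorial. The algorithm therefore terminates.

If it outputs \emph{yes} then it has found a suitable disc for $K$ or for its
mirror image, and reflection preserves both kinds of disc. Conversely, if a
suitable disc exists then Theorem~\ref{t-bound} places one in the list.
\end{proof}

\begin{corollary}
The clasp number of every knot is computable, as is the ribbon number of every
ribbon knot. Moreover, it is decidable whether a knot is ribbon if and only if
there is a computable function $f$ such that every ribbon knot with an $n$-crossing
diagram has $r(K)\leq f(n)$.
\end{corollary}

\begin{proof}
For the first statement, run Algorithm~\ref{a-disc} with $r=0,1,2,\dots$ until it
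outputs \emph{yes}. Given $f$, a single run with $r=f(n)$ decides whether $K$ is
ribbon. Conversely, if ribbon knots can be recognised then we can compute the
largest ribbon number amongst the finitely many $n$-crossing diagrams of ribbon
knots.
\end{proof}

\section{Discussion}\label{s-disc}

The proof of Theorem~\ref{t-bound} uses very little about discs. It needs only that
the object we seek has bounded complexity, and that it meets $\bd M$ in a bounded
way. As a further example, consider Krebes' problem of deciding whether a given
tangle occurs in a given knot \cite{krebes}. Here a \emph{tangle} $(B,\tau)$ is a
non-empty system of disjoint properly embedded arcs in a ball.

\begin{corollary}
Given a tangle $(B,\tau)$ and a knot $K$, it is decidable whether there is a ball
$B'\subset S^3$ for which $(B',B'\cap K)$ is homeomorphic to $(B,\tau)$.
\end{corollary}

\begin{proof}
Fix a triangulation of $(B,\tau)$ in which a regular neighbourhood of $\tau$ is a
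subcomplex. Such a ball $B'$ meets the boundary of the knot exterior $M$ in
meridional annuli, one for each arc of $\tau$. By an isotopy we can make these
annuli standard, and move any twisting of their triangulations into the gaps
between them. A neighbourhood of $\bd M\cup(B'\cap M)$ is then a bounded shell. As
in Theorem~\ref{t-bound}, we obtain a bounded triangulation of $(S^3,K)$ that
refines a copy of $(B,\tau)$. We search for this as in Algorithm~\ref{a-disc}.
\end{proof}

Our results have two clear limits. First, we do not decide whether a knot is
ribbon, since we have no computable bound on the ribbon number. For a knot that is
not ribbon, Algorithm~\ref{a-disc} outputs \emph{no} for every $r$.

Second, the bounds are enormous. Each 2-handle in Theorem~\ref{t-absorb} can cost
an exponential increase in size, and the number of these steps grows with the
shell. In principle the algorithm determines the three ribbon numbers left open in
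\cite{fmz}, but we have not run it, and it could not be run in practice. It would
be interesting to know whether the conditions $\cl(K)\leq r$ and $r(K)\leq r$ can be
decided in elementary time, or in polynomial time when $r$ is fixed.

\small
\begin{thebibliography}{99}

\bibitem{bonahon} F.~Bonahon, \emph{Geometric structures on 3-manifolds}, Handbook
of Geometric Topology, North-Holland, 2002, pp.~93--164.

\bibitem{bonahon-otal} F.~Bonahon and J.-P.~Otal, \emph{Vari\'et\'es hyperboliques
\`a g\'eod\'esiques arbitrairement courtes}, Bull. London Math. Soc. \textbf{20}
(1988), 255--261.

\bibitem{comar} T.~Comar, \emph{Hyperbolic Dehn surgery and convergence of Kleinian
groups}, Ph.D. thesis, University of Michigan, 1996.

\bibitem{cs} M.~Culler and P.~B. Shalen, \emph{Varieties of group representations
and splittings of 3-manifolds}, Ann. of Math. (2) \textbf{117} (1983), 109--146.

\bibitem{cs2} M.~Culler and P.~B. Shalen, \emph{Bounded, separating, incompressible
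surfaces in knot manifolds}, Invent. Math. \textbf{75} (1984), 537--545.

\bibitem{fmz} S.~Friedl, F.~Misev and A.~Zupan, \emph{Bounding the ribbon numbers of
knots and links}, arXiv:2408.11618.

\bibitem{hlp} J.~Hass, J.~C. Lagarias and N.~Pippenger, \emph{The computational
complexity of knot and link problems}, J. ACM \textbf{46} (1999), 185--211.

\bibitem{hatcher} A.~Hatcher, \emph{Notes on basic 3-manifold topology}, lecture
notes, Cornell University.

\bibitem{ito} T.~Ito, \emph{A partial classification of 3-dimensional clasp number
two, genus two fibered knots}, arXiv:2602.11612.

\bibitem{jaco} W.~Jaco, \emph{Lectures on three-manifold topology}, CBMS Regional
Conference Series in Mathematics 43, Amer. Math. Soc., 1980.

\bibitem{jo} W.~Jaco and U.~Oertel, \emph{An algorithm to decide if a 3-manifold is
a Haken manifold}, Topology \textbf{23} (1984), 195--209.

\bibitem{jrs} W.~Jaco, J.~H. Rubinstein and E.~Sedgwick, \emph{Finding planar
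surfaces in knot- and link-manifolds}, J. Knot Theory Ramifications \textbf{18}
(2009), 397--446.

\bibitem{jrst} W.~Jaco, J.~H. Rubinstein, J.~Spreer and S.~Tillmann, \emph{Slope
norm and an algorithm to compute the crosscap number}, Algebr. Geom. Topol.
\textbf{24} (2024).

\bibitem{js} W.~Jaco and P.~B. Shalen, \emph{Seifert fibered spaces in 3-manifolds},
Mem. Amer. Math. Soc. \textbf{21} (1979), no.~220.

\bibitem{jt} W.~Jaco and J.~L. Tollefson, \emph{Algorithms for the complete
decomposition of a closed 3-manifold}, Illinois J. Math. \textbf{39} (1995),
358--406.

\bibitem{johannson} K.~Johannson, \emph{Homotopy equivalences of 3-manifolds with
boundaries}, Lecture Notes in Mathematics 761, Springer, 1979.

\bibitem{kk} T.~Kadokami and K.~Kawamura, \emph{An infinite family of prime knots
with a certain property for the clasp number}, arXiv:1405.0143.

\bibitem{kapovich} M.~Kapovich, \emph{Hyperbolic manifolds and discrete groups},
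Progress in Mathematics 183, Birkh\"auser, 2001.

\bibitem{krebes} D.~A. Krebes, \emph{An obstruction to embedding 4-tangles in
links}, J. Knot Theory Ramifications \textbf{8} (1999), 321--352.

\bibitem{lackenby} M.~Lackenby, \emph{Attaching handlebodies to 3-manifolds}, Geom.
Topol. \textbf{6} (2002), 889--904.

\bibitem{mstw} J.~Matou\v{s}ek, E.~Sedgwick, M.~Tancer and U.~Wagner,
\emph{Embeddability in the 3-sphere is decidable}, J. ACM \textbf{65} (2018),
Art.~5.

\bibitem{matveev} S.~Matveev, \emph{Algorithmic topology and classification of
3-manifolds}, 2nd ed., Springer, 2007.

\bibitem{meeks-scott} W.~H. Meeks III and P.~Scott, \emph{Finite group actions on
3-manifolds}, Invent. Math. \textbf{86} (1986), 287--346.

\bibitem{mijatovic} A.~Mijatovi\'c, \emph{Triangulations of fibre-free Haken
3-manifolds}, Pacific J. Math. \textbf{219} (2005), 139--186; arXiv:math/0306116.

\bibitem{mizuma} Y.~Mizuma, \emph{An estimate of the ribbon number by the Jones
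polynomial}, Osaka J. Math. \textbf{43} (2006), 365--369.

\bibitem{rubinstein} J.~H. Rubinstein, \emph{An algorithm to recognize the
3-sphere}, Proceedings of the International Congress of Mathematicians (Z\"urich,
1994), Birkh\"auser, 1995, pp.~601--611.

\bibitem{schmalian} M.~Schmalian, \emph{An algorithm for finding minimal volume
hyperbolic links and the Dehn parental test}, arXiv:2503.05671.

\bibitem{shibuya} T.~Shibuya, \emph{Some relations among various numerical
invariants for links}, Osaka J. Math. \textbf{11} (1974), 313--322.

\bibitem{thompson} A.~Thompson, \emph{Thin position and the recognition problem for
$S^3$}, Math. Res. Lett. \textbf{1} (1994), 613--630.

\bibitem{thurston} W.~P. Thurston, \emph{A norm for the homology of 3-manifolds},
Mem. Amer. Math. Soc. \textbf{59} (1986), no.~339, 99--130.

\end{thebibliography}

\end{document}
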